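\documentclass[11pt]{amsart}

\usepackage{amsfonts,amssymb,mathtools}
\usepackage[letterpaper,left=1.25in,right=1.25in,top=1.4in,bottom=1.25in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Pk}{\mathbb{P}^k}
\newcommand{\Pt}{\mathbb{P}^2}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Fatou components of prescribed topology]{Fatou components of prescribed topology in $\mathbb{CP}^k$: rational convexity and transverse endomorphisms}
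\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a compact, connected, strictly pseudoconvex domain in $\mathbb{CP}^k$ is rationally convex if and only if it can be made into a Fatou component of a holomorphic endomorphism by attaching an arbitrarily thin collar. The endomorphism can be chosen hyperbolic. For $k\geq 3$ we deduce that the finite homotopy types of Fatou components are exactly those of the connected complexes of dimension at most $k$. The maps are built from sections of a positive line bundle that are uniformly transverse in the sense of Donaldson.

Among the applications, the complement of any projective hypersurface is diffeomorphic to a Fatou component. For $k\geq3$ we determine the possible Betti numbers of an immediate attracting basin, and we show that no algorithm decides whether such a basin is simply connected. We also prove that the Fatou components of postcritically finite endomorphisms are diffeomorphic to balls, which answers a question of Hruska and Roeder.
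\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the question of which manifolds occur as Fatou components of a holomorphic endomorphism $f$ of $\Pk=\mathbb{CP}^k$. All endomorphisms will have degree at least two. We write $U(f)$ for the Fatou set, where the iterates of $f$ are locally normal, and $J(f)$ for its complement. On the Riemann sphere an immediate attracting basin is either simply or infinitely connected, while a preperiodic Fatou component can have any finite connectivity \cite{BKL}.

When $k>1$, the Fatou components are Stein and Kobayashi hyperbolic \cite{FS,U94}. Hruska and Roeder \cite{HR} used linking numbers with the Green's current to find many endomorphisms of $\Pt$ having a Fatou component with infinitely generated first homology. Roeder \cite{Roe} then proved that an Axiom A polynomial skew product either has such a component or has only balls as Fatou components. These results rely on an invariant line or an invariant fibration, and \cite{HR} asks what governs the topology for a general endomorphism.

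Our answer is in terms of rational convexity. A compact set $K\subsetneq\Pk$ is \emph{rationally convex} if every point outside $K$ lies on an algebraic hypersurface that misses $K$. By a \emph{domain} we mean a compact submanifold of real dimension $2k$ with non-empty smooth boundary. We call a domain $W$ a \emph{core} of an open set $\Omega\supset W$ if $\Omega\setminus\Int W$ is diffeomorphic to $\partial W\times[0,\infty)$. In that case $\Omega$ is diffeomorphic to $\Int W$. It follows from work of Duval--Sibony and Guedj, recalled in Section \ref{SEC:CONVEX}, that every Fatou component is exhausted by strictly pseudoconvex, rationally convex domains. Our main result is that each such domain is itself a Fatou component, up to a collar.

\begin{thm}\label{THM:MAIN}
Let $W\subset\Pk$ be a connected, strictly pseudoconvex domain. The following are equivalent.
\begin{enumerate}
\item[(i)] $W$ is rationally convex.
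\item[(ii)] Every neighborhood of $W$ contains a Fatou component $\Omega\supset W$ of some endomorphism of $\Pk$.
\item[(iii)] Every neighborhood of $W$ contains a Fatou component $\Omega$ of a hyperbolic endomorphism $f$ of $\Pk$ such that $W$ is a core of $\Omega$.
\end{enumerate}
In {\rm (iii)} one can arrange that $\Omega$ lies in the basin of an attracting fixed point, and that all endomorphisms close to $f$ have such a component. If $W\subset\CC^k$ is polynomially convex, then $f$ can be taken to be a polynomial endomorphism.
\end{thm}

\noindent
Here \emph{hyperbolic} means that the chain recurrent set is a hyperbolic set, which implies Axiom A. For $k\geq3$, Cieliebak and Eliashberg \cite{CE} have determined the topology of rationally convex domains in $\CC^k$. Theorem \ref{THM:MAIN} therefore leads to a classification.

\begin{thm}\label{THM:CLASS}
Suppose that $k\geq3$.
\begin{enumerate}
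\item[(a)] A connected domain $M\subset\CC^k$ is isotopic in $\Pk$ to a core of a Fatou component if and only if it has a handle decomposition with no handle of index greater than $k$.
\item[(b)] A connected finite complex is homotopy equivalent to a Fatou component of an endomorphism of $\Pk$ if and only if it is homotopy equivalent to a finite complex of dimension at most $k$.
\end{enumerate}
All of these types are realized by hyperbolic endomorphisms. Every finitely presented group is the fundamental group of a Fatou component of a hyperbolic polynomial endomorphism of $\Pk$.
\end{thm}

\noindent
Both theorems are proved in Section \ref{SEC:PREPERIODIC}. Theorem \ref{THM:MAIN} also has concrete consequences in $\Pt$. For instance, the complement of any plane curve is diffeomorphic to a Fatou component (Example \ref{EX:COMPLEMENT}).

The components constructed for Theorem \ref{THM:MAIN} are strictly preperiodic. A periodic component is a branched cover of itself, so its topology tends to be repeated infinitely often. In Section \ref{SEC:IMMEDIATE} we prescribe the piece that is repeated.

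\begin{thm}\label{THM:IMMEDIATE}
Let $W\subset\CC^k$ be a connected, strictly pseudoconvex, rationally convex domain. Every neighborhood of $W$ contains the immediate basin $\Omega\supset W$ of an attracting fixed point of a hyperbolic endomorphism of $\Pk$, such that $\Omega$ is homotopy equivalent to the wedge of a countably infinite number of copies of $W$. If $W$ is polynomially convex, the endomorphism can be taken polynomial.
\end{thm}

\begin{cor}\label{COR:BETTI}
For $k\geq3$, the vectors of Betti numbers $(b_1,\ldots,b_k)$ of immediate basins of attracting fixed points in $\Pk$ are exactly the elements of $\{0,\infty\}^k$.
\end{cor}

Our maps have the form $f=[g_0^m:\cdots:g_k^m]$ with $m$ large. In one variable, high powers of a function defining a lemniscate have been used to approximate prescribed shapes by Julia sets; see \cite{LY,BEL}, which follow \cite{Lin}. Two difficulties appear when $k>1$. First, a domain must be cut out by only $k$ functions. The approximation theorems for such polyhedra in \cite{Bis,BLL,Niv} do not control their topology. Second, the critical hypersurface always meets the Julia set, so it cannot be kept out of the way as in one variable.

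We deal with both difficulties by one transversality condition on $g=[g_0:\cdots:g_k]$, introduced in Section \ref{SEC:TRANSVERSE}. We achieve it with the quantitative transversality of Donaldson \cite{Don} and Auroux \cite{Aur}, imposed along a real hypersurface as in the work of Mohsen \cite{Moh} and of Giroux and Pardon \cite{GP}. The construction in \cite{GP} of a single function whose sublevel set has the topology of a given Stein domain is the closest precedent for this step. In Section \ref{SEC:BASIN} we show that transversality yields an invariant family of covectors, which controls the topology of all iterated preimages at once.

In Section \ref{SEC:FURTHER} we turn to two problems from \cite{HR}. The first is to find conditions on a general endomorphism that detect simple connectivity. For individual basins we show that there is no effective condition.

\begin{thm}\label{THM:UNDECIDABLE}
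Let $k\geq3$. Consider the polynomial endomorphisms of $\Pk$ with coefficients in $\QQ(i)$ for which the origin lies in the immediate basin of an attracting fixed point. No algorithm decides, given such a map, whether this basin is simply connected.
\end{thm}

The second problem is whether the Fatou set of a postcritically finite endomorphism of $\Pt$ has trivial homology. Every Fatou component of such a map lies in a superattracting basin. This is due to Rong \cite{Ron} for $k=2$, and to Sun and Zhao, in the recent preprint \cite{SZ}, for all $k$. The next theorem therefore gives a positive answer in every dimension.

\begin{thm}\label{THM:PCF}
Every component of an attracting basin of a postcritically finite endomorphism of $\Pk$ is diffeomorphic to $\RR^{2k}$.
\end{thm}

\noindent
We end with two questions that our construction leaves open.

\section{Rational convexity}
\label{SEC:CONVEX}

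We use homogeneous coordinates $[Z_0:\cdots:Z_k]$ and identify $\CC^k$ with $\{Z_0\neq0\}$, with coordinates $x_j=Z_j/Z_0$. A \emph{polynomial endomorphism} is an endomorphism of $\Pk$ that extends a polynomial map of $\CC^k$. A \emph{coordinate subspace} is a non-empty subspace of $\Pk$ on which some set of the $Z_j$ vanishes. This includes $\Pk$ itself and the $k+1$ vertices. We abbreviate plurisubharmonic by PSH.

For a compact subset $K$ of an open set $X$, let $\widehat K_X$ be its hull with respect to the holomorphic functions on $X$. We say that $K$ is $\OO(X)$-convex if $\widehat K_X=K$. If $Q$ is a non-constant homogeneous polynomial, then $V=\{Q\neq0\}$ is affine, and hence Stein. We will use two facts from \cite[Chapter 5]{Hor} about a compact set $K\subset V$ and an open set $X\supset\widehat K_V$.
\begin{enumerate}
\item[(S1)] There is a smooth strictly PSH exhaustion $\varphi$ of $V$ with $\varphi<0$ on $K$ and $\{\varphi\leq1\}\subset X$. Its closed sublevel sets are $\OO(V)$-convex.
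\item[(S2)] We have $\widehat K_V\subset\widehat K_X$. Indeed, by the Oka--Weil Theorem, functions holomorphic on $X$ are uniform limits on $\widehat K_V$ of functions holomorphic on $V$.
\end{enumerate}
An $\OO(V)$-convex compact set $K$ is rationally convex. To see this, let $x\in V\setminus K$. Regular functions are dense in $\OO(V)$, so some $h=P/Q^n$ has $|h(x)|>\max_K|h|$. The hypersurface $P=h(x)Q^n$ contains $x$ and misses $K$.

\begin{lem}\label{LEM:AFFINE}
Let $K$ be a compact subset of an open set $X\subsetneq\Pk$. Suppose that each point outside $X$ lies on a hypersurface missing $K$. Then there is an affine set $V=\{Q\neq0\}$ containing $K$ with $\widehat K_V\subset\widehat K_X$.
\end{lem}

\begin{proof}
For $x\notin X$ choose a form $Q_x$ that vanishes at $x$ and nowhere on $K$. Choose a form $P_x$ of the same degree with $P_x(x)\neq0$ and $|P_x/Q_x|<1$ on $K$. Finitely many of the open sets $\{|P_x|>|Q_x|\}$ cover $\Pk\setminus X$. If $Q$ is the product of the corresponding $Q_x$, then $\widehat K_V\subset X$, and (S2) applies.
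\end{proof}

The Julia set is the support of the Green's current $T$, a closed positive $(1,1)$ current \cite{FS,U94}. Extending a theorem of Duval and Sibony \cite{DS}, Guedj \cite{Gue} proved that the support of any non-zero closed positive $(1,1)$ current on $\Pk$ is a Hausdorff limit of algebraic hypersurfaces.

\begin{prop}\label{PROP:EXHAUST}
Each compact subset $K$ of a Fatou component $\Omega$ lies in the interior of a strictly pseudoconvex, rationally convex domain contained in $\Omega$.
\end{prop}

\begin{proof}
Let $x\in J(f)$. Move a hypersurface that is Hausdorff close to $J(f)$ by a small unitary map so that it passes through $x$. It still misses $K$. Lemma \ref{LEM:AFFINE} gives $V$ with $\widehat K_V\subset\widehat K_{U(f)}\subset\Omega$. Now apply (S1) with $X=\Omega$, and take $\{\varphi\leq c\}$ for a regular value $c\in(0,1)$.
\end{proof}

\begin{lem}\label{LEM:METRIC}
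Let $W$ be a strictly pseudoconvex, rationally convex domain. There are a form $Q$ of some degree $q$ and a smooth, positively curved metric on $\OO(q)$ such that $\rho=-\log|Q|$ is a defining function for $W$. That is, $W=\{\rho\leq0\}$ and $d\rho\neq0$ on $\partial W$. If $W\subset\CC^k$ is polynomially convex, one can take $Q=Z_0$.

Moreover, let $V=\{Q\neq0\}$ and $a\in V\setminus W$. If $W_0$ is a sufficiently small round ball about $a$ in an affine chart, then $W\cup W_0$ is $\OO(V)$-convex.
\end{lem}

\begin{proof}
Since $W$ is strictly pseudoconvex and lies in a Stein manifold, it has a defining function $\alpha$ that is strictly PSH near all of $W$. For small $c>0$ the neighborhood $X=\{\alpha<c\}$ is Stein and $W$ is $\OO(X)$-convex. By Lemma \ref{LEM:AFFINE}, $W$ is $\OO(V)$-convex for some $V=\{Q\neq0\}$. In the polynomially convex case we take $V=\CC^k$.

Let $\varphi$ be given by (S1), and let $\delta>0$ be small. A regularized maximum of $\delta\alpha$ and $\varphi$ on $\{\varphi\leq1\}$ equals $\delta\alpha$ near $W$ and equals $\varphi$ near $\{\varphi=1\}$. Extended by $\varphi$, it is a defining function $\alpha'$ for $W$ that is strictly PSH on $V$. Repeat this step with $\alpha'$ in place of $\alpha$, and with $\log(|Z|^q/|Q(Z)|)-A$ in place of $\varphi$, where $A$ is a large constant. Call the result $\rho$. Declaring $|Q|=e^{-\rho}$ defines a positively curved metric over $V$. Near $\{Q=0\}$ it is a constant multiple of the Fubini--Study metric, so it extends to $\Pk$.

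For the last assertion, shrink $X$ so that it is disjoint from an open round ball $X_0$ about $a$. The set $W\cup\{a\}$ is $\OO(V)$-convex, so by (S1) it has a compact $\OO(V)$-convex neighborhood in $X\cup X_0$. If $W_0$ lies in this neighborhood, then (S2) applies to $W\cup W_0$, which is $\OO(X\cup X_0)$-convex.
\end{proof}

\section{Transverse endomorphisms of $\Pk$}
\label{SEC:TRANSVERSE}

For an endomorphism $g=[g_0:\cdots:g_k]$ and a point $x\in\Pk$, let $I(x)$ be the set of indices $i$ for which $|g_i(x)|$ is maximal.

\begin{defn}\label{DEFN:TRANSVERSE}
The endomorphism $g$ is \emph{transverse} if, for every $x\in\Pk$ and every coordinate subspace $L$ containing $x$, the map $[g_i]_{i\in I(x)}$ from $L$ to $\mathbb{P}^{\#I(x)-1}$ is a submersion at $x$.
\end{defn}

\noindent
Equivalently, no non-trivial linear combination of the $g_i$, $i\in I(x)$, vanishes at $x$ together with its derivative along $L$. We construct transverse endomorphisms adapted to a given domain, and then show that they give rise to hyperbolic maps.

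\subsection{Quantitative transversality}

Let $\mathcal H$ be a line bundle on $\Pk$ with a smooth, positively curved metric. We write $\nabla$ for the Chern connection on $\mathcal H^N$, coupled with the Fubini--Study connection for second derivatives. Put $\eps=N^{-1/2}$. For a $k$-tuple of sections $s=(s_1,\ldots,s_k)$, a set $J\subset\{1,\ldots,k\}$ and $c\in\CC^J$, let $s_J=(s_j)_{j\in J}$ and $c\cdot s=\sum_{j\in J}c_js_j$.

The next statement is a variant of the transversality theorems of \cite{Don,Aur,Moh,GP}. We need it for all subcollections $s_J$ and for several submanifolds at once, so we give a proof. It uses Donaldson's peak sections, with the Lov\'asz Local Lemma in place of his inductive globalization.

\begin{prop}\label{PROP:DONALDSON}
Consider finitely many pairs $(Y,\xi)$, where $Y\subset\Pk$ is a closed real submanifold, $\xi$ is a smooth complex subbundle of $T\Pk|_Y$, and $\dim_\RR Y\leq2\rank_\CC\xi+1$. There are $C,\eta>0$ such that, for all large $N$, some $k$-tuple $s$ of holomorphic sections of $\mathcal H^N$ satisfies
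\begin{equation}\label{EQN:BOUND}
|s|+\eps|\nabla s|+\eps^2|\nabla^2s|\leq C\quad\text{on }\Pk,
\end{equation}
and also
\begin{equation}\label{EQN:TRANS}
|s_J(x)|+\eps\,\big|(c\cdot\nabla s)|_{\xi_x}\big|\geq\eta
\end{equation}
for every pair $(Y,\xi)$, every $x\in Y$, every non-empty $J$ and every unit vector $c\in\CC^J$.
\end{prop}

\begin{proof}
In this proof $C$ denotes constants that depend on neither $N$ nor $\eta$.

For each $p\in\Pk$, take affine coordinates $z$ centered at $p$, obtained from the standard ones by a unitary map. On a ball of fixed radius there is a holomorphic frame $e$ of $\mathcal H$ with $|e|=\exp(-\varphi)$, where $|z|^2/C\leq\varphi\leq C|z|^2$ and the derivatives of $\varphi$ are bounded uniformly in $p$. Given $a\in\CC^k$ and a $k\times k$ matrix $A$, with all entries in the unit disc, consider $(a+Az/\eps)\,e^N$ multiplied by a fixed cut-off function. Its $\bar\partial$ is $O(\exp(-N/C))$. By H\"ormander's $L^2$ estimate and interior elliptic estimates, it is made holomorphic by a correction that is linear in $(a,A)$ and is $O(\exp(-N/C))$ in the $C^2$ norm. Call the resulting tuple $\sigma_p$. The formula $\nabla(ue^N)=(du-2Nu\,\partial\varphi)e^N$ gives the following for large $N$.
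\begin{enumerate}
\item[(P1)] $\eps^j|\nabla^j\sigma_p(x)|\leq C\exp\big(-\dist(x,p)^2/C\eps^2\big)$ for $j=0,1,2$ and all $x$.
\item[(P2)] If $\dist(x,p)\leq\eps$, then the linear map $(a,A)\mapsto(\sigma_p(x),\eps\nabla\sigma_p(x))$ is an isomorphism whose inverse has norm at most $C$.
\end{enumerate}

Let $\Lambda$ be a maximal $\eps$-separated subset of $\Pk$. For $D\geq1$, a ball of radius $D\eps$ contains at most $CD^{2k}$ of its points. For each $p\in\Lambda$ choose the entries of $(a,A)$ uniformly in the unit disc, all choices being independent. Let $s=\sum_{p\in\Lambda}\sigma_p$. By (P1), the sum $s$ and all of its partial sums satisfy \eqref{EQN:BOUND}.

Let $\eta$ be small and put $D=\log(1/\eta)$. For $q\in\Lambda$, let $s^q$ be the sum of those $\sigma_p$ with $\dist(p,q)\leq D\eps$. Write $\Phi(s;x,c)$ for the left side of \eqref{EQN:TRANS}. If $\dist(x,q)\leq\eps$, then (P1) gives
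\begin{equation}\label{EQN:TAIL}
|\Phi(s;x,c)-\Phi(s^q;x,c)|\leq C\exp(-D^2/C)\leq\eta.
\end{equation}
Let $E_q$ be the event that $\Phi(s^q;x,c)\leq2\eta$ for some $(Y,\xi)$, $J$, $c$ and some $x\in Y$ with $\dist(x,q)\leq\eps$.

We claim that $E_q$ has probability at most $C\eta$. Fix $(Y,\xi)$ and $J$, and put $l=\rank\xi$. The function $\Phi(s^q;x,c)$ is Lipschitz in $x$ with constant $C/\eps$, and Lipschitz in $[c]\in\mathbb{P}(\CC^J)$ with constant $C$. Choose an $\eta\eps$-net among the relevant points $x$, and an $\eta$-net in $\mathbb{P}(\CC^J)$. Their product has at most $C\eta^{-\dim Y-(2\#J-2)}$ points. If $\Phi\leq2\eta$ somewhere, then $\Phi\leq C\eta$ at one of them. At a fixed $(x,c)$, this inequality confines $(s^q(x),\eps\nabla s^q(x))$ to the $C\eta$-neighborhood of a complex subspace of codimension $\#J+l$. Condition on all coefficients except those of $\sigma_q$. By (P1) and (P2), the probability of the inequality is at most $C\eta^{2\#J+2l}$. Summing over the net gives $C\eta^{2l+2-\dim Y}\leq C\eta$, as claimed.

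The event $E_q$ is independent of the family of all $E_{q'}$ with $\dist(q,q')>2D\eps$, and at most $CD^{2k}$ events lie outside that family. The Local Lemma \cite{EL} says that if each of finitely many events has probability at most $\pi$ and is independent of a family containing all but $\Delta$ of the events, with $4\pi\Delta\leq1$, then with positive probability none of them occurs. Here $\pi\Delta\leq C\eta(\log(1/\eta))^{2k}$. So the lemma applies for a fixed small $\eta$ and all large $N$. Every point is within $\eps$ of $\Lambda$, so if no $E_q$ occurs then \eqref{EQN:TAIL} gives \eqref{EQN:TRANS}.
\end{proof}

\subsection{Transverse endomorphisms adapted to a domain}

We write $\|\cdot\|$ for the maximum norm on $\CC^k$. A point is transverse to a real hypersurface when it does not lie on it.

\begin{prop}\label{PROP:POLYHEDRON}
Let $W$, $Q$ and $\rho$ be as in Lemma \ref{LEM:METRIC}, and suppose that every coordinate subspace is transverse to $\partial W$. Given $\theta>0$, there are $t\in(0,\theta)$, an integer $N$ and a transverse endomorphism $g$, with $g_0$ a constant multiple of $Q^N$, such that $u=(g_1/g_0,\ldots,g_k/g_0)$ has the following properties.
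\begin{enumerate}
\item[(a)] $\|u\|<1$ on $W$, and $\|u\|>1$ on $\{\rho=t\}$.
\item[(b)] On $S=\{0\leq\rho\leq t\}$ we have $u\neq0$ and $\big|\frac1{2N}du_j-u_j\,\partial\rho\big|\leq\theta\|u\|$ for all $j$.
\end{enumerate}
\end{prop}

\begin{proof}
For a coordinate subspace $L$, let $\xi^L=TL\cap\ker\partial\rho$. Near $\partial W\cap L$ this is a bundle of rank $\dim L-1$. Apply Proposition \ref{PROP:DONALDSON} to $\mathcal H=\OO(q)$ and to all the pairs $(L,TL)$ and $(\partial W\cap L,\xi^L)$. Put $t=\eps^{3/2}$, so that $t\to0$ and $Nt=N^{1/4}\to\infty$. Throughout the proof $N$ is large.

By transversality, every point of $S\cap L$ is within $O(t)$ of $\partial W\cap L$. The left side of \eqref{EQN:TRANS} is Lipschitz with constant $O(1/\eps)$. So, after decreasing $\eta$, the inequality \eqref{EQN:TRANS} holds for $\xi^L$ on all of $S\cap L$. Since $\{Q=0\}$ has dimension $k-1$, an arbitrarily small perturbation of $s$ ensures that $Q,s_1,\ldots,s_k$ have no common zero. We make this perturbation, and then fix $C\geq1\geq\eta$, independent of $N$, for which all these estimates hold. For $L=\Pk$ the bundle $\xi^L$ has rank $k-1$, so at each point of $S$ some unit vector $c\in\CC^k$ makes $c\cdot\nabla s$ vanish on it. Hence
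\begin{equation}\label{EQN:LOWER}
|s|\geq\eta\quad\text{on }S.
\end{equation}

Fix $\lambda>5kC/\eta$, and define an endomorphism by
\[
g_0=e^{Nt/2}Q^N,\qquad g_j=\lambda^js_j\quad(1\leq j\leq k).
\]
Then $|g_0|=e^{N(t/2-\rho)}$ and $\nabla g_0=-2Ng_0\,\partial\rho$. Thus $|g_0|\geq e^{Nt/2}$ on $W$ and $|g_0|=e^{-Nt/2}$ on $\{\rho=t\}$. Together with \eqref{EQN:BOUND} and \eqref{EQN:LOWER}, this gives (a). On $S$ the same estimates give
\[
\Big|\frac{du_j}{2N}-u_j\,\partial\rho\Big|=\frac{|\nabla g_j|}{2N|g_0|}\leq\frac{C\lambda^k\eps}{|g_0|}=O(\eps)\,\|u\|,
\]
which proves (b).

Suppose that $g$ fails to be transverse at a point $x\in L$. Let $J=I(x)\setminus\{0\}$. Some non-trivial combination $c_0g_0+c\cdot s$ vanishes at $x$ together with its derivative along $L$. Here $c\in\CC^J$, and $c_0=0$ if $0\notin I(x)$. Since $g_i(x)\neq0$ for $i\in I(x)$, we have $c\neq0$, and we normalize $|c|=1$. We first show that
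\begin{equation}\label{EQN:DEGENERATE}
|c\cdot s(x)|=O(\eps)\qquad\text{and}\qquad(c\cdot\nabla s)|_{\xi_x}=0
\end{equation}
for a subspace $\xi_x$ to which \eqref{EQN:TRANS} applies.

If $0\notin I(x)$, this holds with $\xi_x=T_xL$. Suppose that $0\in I(x)$. Then $0<|g_0(x)|\leq C\lambda^k$, so $0<\rho(x)<\infty$. Eliminating $c_0$ gives
\begin{equation}\label{EQN:ELIMINATE}
c\cdot\nabla s=-2N(c\cdot s)\,\partial\rho\quad\text{on }T_xL.
\end{equation}
Assume for a moment that $\rho(x)>t$. We have $|s_j(x)|\leq|g_0(x)|$ for all $j$. Also $|\partial\rho|=O(e^\rho)$, because $\nabla Q$ is bounded. So for $\xi_x=T_xL$ the left side of \eqref{EQN:TRANS} is $O(Ne^{Nt/2-(N-1)\rho})=O(Ne^{-Nt/2})$. This tends to zero, a contradiction. Hence $x\in S$. There $\partial\rho|_{T_xL}$ is bounded away from zero, so \eqref{EQN:ELIMINATE} and \eqref{EQN:BOUND} give \eqref{EQN:DEGENERATE} with $\xi_x=\xi^L_x$.

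Let $j=\min J$ and $J'=J\setminus\{j\}$. The numbers $\lambda^i|s_i(x)|$, $i\in J$, are all equal, so $|s_i(x)|\leq|s_j(x)|/\lambda$ for $i\in J'$. By \eqref{EQN:TRANS} and \eqref{EQN:DEGENERATE} we have $|s_J(x)|\geq\eta$, and hence $|s_j(x)|\geq\eta/\sqrt k$. The first part of \eqref{EQN:DEGENERATE} now gives
\[
|c_j|\leq k/\lambda+O(\eps)\leq2k/\lambda<1/2.
\]
So $J'$ is non-empty, and $c'=(c_i)_{i\in J'}$ has norm at least $1/2$. On $\xi_x$ we have $c'\cdot\nabla s=-c_j\nabla s_j$. Applying \eqref{EQN:TRANS} to $J'$ and $c'/|c'|$, we obtain
\[
\eta\leq|s_{J'}(x)|+2|c_j|\,\eps|\nabla s_j(x)|\leq5kC/\lambda.
\]
This contradicts the choice of $\lambda$.
\end{proof}

\subsection{Hyperbolicity}

We refer to \cite{Rue,FShyp,Jon} for hyperbolic sets of non-invertible maps. If the chain recurrent set is hyperbolic, then by shadowing it is the closure of the periodic points, so the map is Axiom A. The condition is open, because invariant cone fields persist and the chain recurrent set varies upper semicontinuously.

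\begin{prop}\label{PROP:HYPERBOLIC}
If $g$ is transverse, then $f=[g_0^m:\cdots:g_k^m]$ is hyperbolic for all large $m$.
\end{prop}

\begin{proof}
For $x=[Z_0:\cdots:Z_k]$ put
\[
J_\delta(x)=\{j:|Z_j|>\delta\max_i|Z_i|\},\qquad I_\delta(x)=\{j:|g_j(x)|>(1-\delta)\max_i|g_i(x)|\}.
\]
Transversality on the smallest coordinate subspace through $x$ gives $\#I(x)\leq\#J_0(x)$. If $x_n\to x$ and $\delta_n\to0$, then eventually $I_{\delta_n}(x_n)\subset I(x)$ and $J_{\delta_n}(x_n)\supset J_0(x)$. By compactness we can therefore fix $\delta\in(0,1)$ with $\#I_\delta(x)\leq\#J_\delta(x)$ for all $x$.

Take $m$ so large that $(1-\delta)^m<\delta/2$. If $x'$ is close enough to $f(x)$, then
\[
J_\delta(x')\subset J_{\delta/2}(f(x))\subset I_\delta(x).
\]
So $\#J_\delta$ does not increase along fine pseudo-orbits. Let $x$ belong to the chain recurrent set $\mathcal R$. There are arbitrarily fine pseudo-orbits from $f(x)$ to $x$. Hence $J_\delta(f(x))=I_\delta(x)$, and this set has the same size as $J_\delta(x)$. Since $f(\mathcal R)=\mathcal R$, it follows that at each $x\in\mathcal R$ the coordinates not indexed by $J_\delta(x)$ are at most $(1-\delta)^m$ times the largest one. In particular, $J_\delta$ is locally constant on $\mathcal R$.

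Let $x\in\mathcal R$, and write $J=J_\delta(x)$ and $I=I_\delta(x)$. Use the chart $Z_{\min J}=1$ at $x$, and the chart $Z_{\min I}=1$ at $g(x)$ and $f(x)$. The coordinates of these points are bounded by $1/\delta$. Write tangent vectors as $(v,v')$, where $v$ collects the coordinates indexed by $J$ at $x$, and those indexed by $I$ at $g(x)$ and $f(x)$.

The matrix of $Dg_x$ is bounded independently of $m$. Its block from $v$ to $v$ is square, and we claim that its inverse is uniformly bounded for large $m$. Otherwise, let $m\to\infty$ along a sequence on which $I$ and $J$ are constant, $x\to x_\infty$, and the determinant of the block tends to zero. Then $x_\infty$ lies in the coordinate subspace $L$ spanned by the vertices indexed by $J$. Also $I\subset I(x_\infty)$, because $|g_i(x)|>\delta^{1/m}\max_j|g_j(x)|$ for $i\in I$. The limiting block is the derivative of $[g_i]_{i\in I}$ along $L$, which is onto by transversality. This contradiction proves the claim.

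The derivative of the $m$-th power map at $y=g(x)$ is diagonal, with entries $my_i^{m-1}$. Their moduli lie between $m\delta$ and $m/\delta$ for $i\in I$, and tend to zero uniformly for $i\notin I$. Therefore
\[
Df_x(v,v')=\big(m(Av+A'v'),\ w'\big),\qquad|w'|=o(1)\,(|v|+|v'|),
\]
where $A$, $A^{-1}$ and $A'$ are uniformly bounded. Fix $a>0$ so small that $|Av+A'v'|\geq a|v|$ on the cone $\{|v'|\leq a|v|\}$. For large $m$, $Df$ maps this cone field strictly into itself and expands the vectors in it. It also contracts every vector whose image is not in the interior of the cone. By the cone criterion, $\mathcal R$ is hyperbolic.
\end{proof}

\section{Topology of the basin of attraction}
\label{SEC:BASIN}

\subsection{Adapted endomorphisms}
\label{SUBSEC:ADAPTED}

We now isolate finitely many conditions on $f$ that determine the topology of a basin. Let $B_r\subset\CC^k$ be the open Euclidean ball of radius $r$ about the origin. The data are as follows.
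\begin{itemize}
\item A domain $W=W_0\sqcup W_1$, where $W_0\subset\CC^k$ is connected and $W_1\subset\Pk$ is connected or empty.
\item A defining function $\rho$ for $W$ and a number $t>0$, such that $W^+=\{\rho\leq t\}$ is compact and $\rho$ has no critical point in $S=\{0\leq\rho\leq t\}$. We write $W^+=W_0^+\sqcup W_1^+$.
\item Radii $r$ and $R$ with $W_0^+\subset B_R$, and a number $0<\kappa<r/k$.
\end{itemize}
We require that $W_0$ be positioned so that the coordinate hyperplanes meet it only in a convex cap:
\begin{enumerate}
\item[(A0)] The set $K=\{x\in\Int W_0:\re x_1>-2\}$ is convex and contains $\overline B_r$. The set $\{x\in W_0:\re x_1\leq-1\}$ lies in
\[
\Theta=\{x\in B_R:\re x_j<-\kappa\text{ for all }j\}.
\]
\end{enumerate}

For a covector $\beta=\sum\beta_jdx_j$ at $x\in\CC^k$, put $\|\beta\|=\max|\beta_j|$ and $\|\beta\|_x=\max|x_j\beta_j|$. Then $\|\beta\|_x>0$ exactly when $\beta$ is non-zero on the smallest coordinate subspace through $x$. We call $\beta$ \emph{admissible} if $\beta\neq0$ and $\|\beta\|_x\geq\kappa\|\beta\|$. We call a $(1,0)$ covector $\gamma$ at $x\in W^+$ \emph{good} if $\gamma\neq0$ and, in case $x\in W_0^+$, also $\|\gamma\|_x>\kappa\|\gamma\|$.

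\begin{defn}
An endomorphism $f$ is \emph{adapted} to these data if the following hold.
\begin{enumerate}
\item[(A1)] $f(W^+)\subset\CC^k$, $f(W)\subset B_r$ and $f(\partial W^+)\cap\overline B_R=\emptyset$.
\item[(A2)] If $x\in W^+$, $f(x)\in\overline B_R$ and $\beta$ is admissible at $f(x)$, then $f^*\beta$ is good.
\item[(A3)] On $S$ we have $f\neq0$, and every convex combination of $\partial\rho$ and $\partial\log|f|$ is good.
\end{enumerate}
\end{defn}

\noindent
These conditions are open in $f$. Indeed, $W^+$ is compact, admissibility is a closed condition on unit covectors, and goodness is an open condition.

\begin{prop}\label{PROP:ADAPTED}
Suppose that $W=W_0\sqcup W_1$ is strictly pseudoconvex and rationally convex, that every coordinate subspace is transverse to $\partial W$, and that {\rm (A0)} holds for some $r$, $\kappa$ and $B_R\supset W_0$. After decreasing $\kappa$, one can choose $\rho$ and $t$, with $W^+$ in any given neighborhood of $W$, so that some hyperbolic endomorphism is adapted. If $W\subset\CC^k$ is polynomially convex, this endomorphism can be taken polynomial.
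\end{prop}

\begin{proof}
Decreasing $\kappa$ preserves (A0). Take $Q$ and $\rho$ from Lemma \ref{LEM:METRIC}. By transversality, $\|\partial\rho\|_x>0$ on $\partial W_0$. So for small $\theta$ and $\kappa$, every covector within distance $k\theta$ of $\partial\rho$ at a point of $\{0\leq\rho\leq\theta\}$ is good. Let $t$, $N$, $g$ and $u$ be given by Proposition \ref{PROP:POLYHEDRON}.

Let $\mathcal P$ be the compact set of pairs $(x,c)\in W^+\times\CC^k$ such that $\|u(x)\|=\|c\|=1$, and $c_j=0$ whenever $|u_j(x)|<1$. Since $g$ is transverse, for $(x,c)\in\mathcal P$ the covector $\sum c_jdu_j$ is non-zero on every coordinate subspace through $x$. Decrease $\kappa$ so that all of these covectors are good.

Let $f=[g_0^m:\cdots:g_k^m]$, so that $f=(u_1^m,\ldots,u_k^m)$ on $W^+$. If $Q=Z_0$, this is a polynomial endomorphism. For large $m$ it is hyperbolic by Proposition \ref{PROP:HYPERBOLIC}, and it satisfies (A1) by Proposition \ref{PROP:POLYHEDRON}(a). On $S$ put $w_j=|u_j|^{2m}/\sum_i|u_i|^{2m}$. Then
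\[
\frac1{mN}\,\partial\log|f|-\partial\rho=\sum_{j:\,u_j\neq0}\frac{w_j}{u_j}\Big(\frac{du_j}{2N}-u_j\,\partial\rho\Big).
\]
Since $w_j/|u_j|\leq1/\|u\|$, the right side has norm at most $k\theta$. This proves (A3).

Suppose that (A2) fails for a sequence of exponents $m\to\infty$, at points $x_m$ and admissible covectors $\beta$ with $\|\beta\|=1$. We have
\[
\tfrac1mf^*\beta=\sum_jc_j\,du_j,\qquad\text{where }c_j=u_j(x_m)^{m-1}\beta_j.
\]
Since $|u_j(x_m)|\leq R^{1/m}$, the $c_j$ are bounded. Admissibility gives an index $j$ with $|u_j(x_m)c_j|\geq\kappa$. So along a subsequence $x_m\to x$ and $c\to c^\infty\neq0$. We have $\|u(x)\|\leq1$, and $c_j^\infty=0$ whenever $|u_j(x)|<1$. Thus $(x,c^\infty/\|c^\infty\|)\in\mathcal P$, and $\frac1mf^*\beta$ converges to a good covector. Hence $f^*\beta$ is good for large $m$, a contradiction.
\end{proof}

\subsection{The Fatou components of an adapted endomorphism}

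\begin{prop}\label{PROP:TOPOLOGY}
Suppose that {\rm (A0)} holds and that $f$ is adapted. Then $f$ has an attracting fixed point in $B_r$. Let $\Omega_0$ be its immediate basin.
\begin{enumerate}
\item[(a)] We have $W_0\subset\Omega_0\subset W_0^+$, and $\Omega_0$ is homotopy equivalent to the wedge of a countably infinite number of copies of $W_0$.
\item[(b)] If $W_0$ is a round ball about the origin and $W_1\neq\emptyset$, then $W_1$ is a core of a Fatou component $\Omega_1\subset W_1^+$ with $f(\Omega_1)=\Omega_0$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $f(\overline B_r)\subset B_r$, the Schwarz Lemma gives an attracting fixed point that attracts all of $B_r$. Let $F$ be the restriction of $f$ to $W_0^+$. Thus, for $A\subset B_R$, the set $F^{-n}(A)$ consists of the points $x$ with $x,\ldots,f^{n-1}(x)\in W_0^+$ and $f^n(x)\in A$. By (A1), $F^{-n}(B_R)$ is open, and $F^n:F^{-n}(B_R)\to B_R$ is proper. It is therefore a finite branched covering, of degree $e^n$ for some $e\geq1$.

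\smallskip
\noindent\emph{Step 1: collars.}
For domains $D\subset\Int D'$ contained in $B_R$, write $D\prec D'$ if there is a smooth function $\phi:D'\setminus\Int D\to[0,1]$ such that $\phi^{-1}(0)=\partial D$, $\phi^{-1}(1)=\partial D'$, and $\partial\phi$ is everywhere admissible. Such a function has no critical points, so $D'$ is obtained from $D$ by attaching a collar $\partial D\times[0,1]$. Applying (A2) to $\partial(\phi\circ F)=F^*\partial\phi$, we see that
\begin{equation}\label{EQN:PULLBACK}
D\prec D'\quad\text{implies}\quad F^{-1}(D)\prec F^{-1}(D').
\end{equation}

We need two instances of this relation. The first is
\begin{equation}\label{EQN:COLLAR1}
W_0\prec F^{-1}(\overline B_r).
\end{equation}
Put $\psi=\log(|f|/r)$. On the region between the two domains we have $\rho\geq0\geq\psi$, and by (A1) these functions have no common zero. Let $\phi=\rho/(\rho-\psi)$. Then $\partial\phi=(\rho\,\partial\psi-\psi\,\partial\rho)/(\rho-\psi)^2$ is admissible by (A3).

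The second is
\begin{equation}\label{EQN:COLLAR2}
\overline B_r\prec D\quad\text{for every convex domain $D\subset B_R$ with $\overline B_r\subset\Int D$.}
\end{equation}
Let $\nu$ be the Minkowski functional of $D$, and let $\phi=(|x|/r-1)/(|x|/r-\nu)$. At a point where $\phi=\tau$, the function $\nu_\tau=(1-\tau)|x|/r+\tau\nu$ equals $1$, and $\partial\phi$ is a positive multiple of $\beta=\partial\nu_\tau$. The function $\nu_\tau$ is convex, positively homogeneous and at most $|x|/r$, so $\|\beta\|\leq1/(2r)$. Euler's identity $2\re\sum x_j\beta_j=1$ gives $\|\beta\|_x\geq1/(2k)$. Since $\kappa<r/k$, the covector $\beta$ is admissible.

\smallskip
\noindent\emph{Step 2: new copies of $W_0$.}
Let $E_n=F^{-n}(\Int W_0)$. We have
\[
E_n\subset F^{-n-1}(B_r)\subset F^{-n-1}(K)\subset E_{n+1}.
\]
The first inclusion is a homotopy equivalence, by \eqref{EQN:PULLBACK} and \eqref{EQN:COLLAR1}. So is the second, by \eqref{EQN:PULLBACK} and \eqref{EQN:COLLAR2} applied to an exhaustion of $K$ by convex domains.

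For the third inclusion, put $Y=\Theta\cap\Int W_0$. By (A0) we have $\Int W_0=K\cup Y$. The intersection $K\cap Y=K\cap\Theta$ is convex. It is non-empty, because $B_r$ meets $\Theta$. As $K$ is also convex, $Y$ is homotopy equivalent to $W_0$.

At a point of $\Theta$ every non-zero covector is admissible. By (A2), its pull-back under $F^{n+1}$ is non-zero. So $F^{n+1}$ is unbranched over the convex set $\Theta$, and is a trivial covering there. Consequently $E_{n+1}$ is the union of $F^{-n-1}(K)$ and $e^{n+1}$ disjoint open copies of $Y$. Each copy meets $F^{-n-1}(K)$ in a copy of the contractible set $K\cap\Theta$. By induction, all the $E_n$ are connected, and $E_n\subset E_{n+1}$ is, up to homotopy, the inclusion of $E_n$ in its wedge with $e^{n+1}$ copies of $W_0$. We obtain a weak homotopy equivalence, and hence a homotopy equivalence, from the infinite wedge to $\bigcup E_n=\bigcup F^{-n}(B_r)$.

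\smallskip
\noindent\emph{Step 3: the immediate basin.}
Let $G_n$ be the component of $f^{-n}(B_r)$ containing $B_r$, so that $\Omega_0=\bigcup G_n$. We show by induction that $G_n=F^{-n}(B_r)$. Since $f(G_{n+1})\subset G_n\subset B_R$, the connected set $G_{n+1}$ misses $\partial W^+$. Hence it lies in $W_0^+$, and so in $F^{-n-1}(B_r)$. The latter set is connected by Step 2, so the two are equal. This proves (a).

\smallskip
\noindent\emph{Step 4: the preperiodic component.}
If $W_0$ is a round ball, Step 1 gives a chain
\[
\overline B_r\prec W_0\prec F^{-1}(\overline B_r)\prec F^{-1}(W_0)\prec F^{-2}(\overline B_r)\prec\cdots
\]
that exhausts $\Omega_0$. Pull it back by the restriction $F_1$ of $f$ to $W_1^+$. By (A2) the functions $\phi\circ F_1$ have no critical points, so each domain of the new chain is obtained from the previous one by attaching a collar. The first of them, $F_1^{-1}(\overline B_r)$, is obtained from $W_1$ by attaching a collar, by the proof of \eqref{EQN:COLLAR1}. Hence $W_1$ is a core of the connected open set $\Omega_1=F_1^{-1}(\Omega_0)$. The Fatou component containing $\Omega_1$ is mapped onto $\Omega_0\subset B_R$. So it misses $\partial W_1^+$, and therefore equals $\Omega_1$.
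\end{proof}

\section{Application to preperiodic Fatou components}
\label{SEC:PREPERIODIC}

\begin{proof}[Proof of Theorem \ref{THM:MAIN}]
Clearly (iii) implies (ii). Assume (ii), and let $x\notin W$. Some Fatou component contains $W$ but not $x$. By Proposition \ref{PROP:EXHAUST}, some rationally convex set contains $W$ but not $x$. So $x$ lies on a hypersurface missing $W$, which proves (i).

Assume (i). Put $W_1=W$, and let $V$ be as in Lemma \ref{LEM:METRIC}. By Sard's Theorem we can choose homogeneous coordinates in which every coordinate subspace is transverse to $\partial W_1$ and the origin lies in $V\setminus W_1$. In the polynomially convex case a translation of $\CC^k$ achieves this. Let $W_0$ be a round ball about the origin of small radius, less than $1$. By Lemma \ref{LEM:METRIC}, $W_0\sqcup W_1$ is $\OO(V)$-convex. So it is rationally convex, and it is polynomially convex if $V=\CC^k$. The coordinate subspaces are transverse to $\partial W_0$, and (A0) holds with $K=\Int W_0$. Propositions \ref{PROP:ADAPTED} and \ref{PROP:TOPOLOGY}(b) now give (iii), with $\Omega$ in the basin of an attracting fixed point. The conclusion persists under perturbation, because being adapted and being hyperbolic are open conditions.
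\end{proof}

For Theorem \ref{THM:CLASS} we use three results from the literature. In each of them $k\geq3$.
\begin{enumerate}
\item[(T1)] (Cieliebak--Eliashberg \cite[Theorems 1.2, 1.3 and 1.7]{CE}.) A domain $M\subset\CC^k$ built from handles of index at most $k$ is isotopic to a strictly pseudoconvex, rationally convex domain. If also $H_k(M;G)=0$ for every abelian group $G$, the latter can be taken polynomially convex.
\item[(T2)] (Wall \cite{W71}.) If $M$ is a compact connected $2k$-manifold and the pair $(M,\partial M)$ is $(k-1)$-connected, then $M$ is built from $\partial M$ by handles of index at least $k$. Dually, it has a handle decomposition with handles of index at most $k$.
\item[(T3)] (Stallings and Wall; see the Embedding Theorem of \cite{W66}.) A connected finite complex $X$ of dimension at most $k$ is homotopy equivalent to a domain $M\subset\RR^{2k}$ with connected boundary for which $\pi_1(\partial M)\to\pi_1(M)$ is an isomorphism.
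\end{enumerate}

\begin{lem}\label{LEM:COMPLEX}
Let $k\geq3$. Every connected finite complex $X$ of dimension at most $k$ is homotopy equivalent to a strictly pseudoconvex, rationally convex domain in $\CC^k$. If $\dim X<k$, the domain can be taken polynomially convex.
\end{lem}

\begin{proof}
Take $M$ from (T3). Poincar\'e--Lefschetz duality with coefficients in $\ZZ[\pi_1M]$ gives $H_j(M,\partial M)\cong H^{2k-j}(X)=0$ for $j<k$. By the Hurewicz Theorem, $(M,\partial M)$ is $(k-1)$-connected. Now apply (T2) and (T1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:CLASS}]
The existence statements follow from Theorem \ref{THM:MAIN}, together with (T1) for part (a) and Lemma \ref{LEM:COMPLEX} for part (b). For the assertion about groups, take $X$ to be the $2$-complex of a presentation.

Suppose that $M$ is a core of a Fatou component $\Omega$. Proposition \ref{PROP:EXHAUST} gives a strictly pseudoconvex, rationally convex domain $W\subset\Omega$ with $M\subset\Int W$. Enlarge $M$ along its collar to a core $M'$ with $W\subset\Int M'$. The inclusion of pairs
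\[
(\Omega,\Omega\setminus\Int M')\subset(\Omega,\Omega\setminus\Int M)
\]
is a homotopy equivalence, and it factors through $(\Omega,\Omega\setminus\Int W)$. The last pair is $(k-1)$-connected, since a strictly PSH Morse function on $W$ has no critical point of index greater than $k$. Hence $(M,\partial M)\simeq(\Omega,\Omega\setminus\Int M)$ is $(k-1)$-connected, and (T2) completes (a).

A Fatou component is Stein, so it has the homotopy type of a complex of dimension at most $k$. If it also has the homotopy type of a finite complex, then, since $k\geq3$, it has that of a finite complex of dimension at most $k$ \cite{W65}. This completes (b).
\end{proof}

\begin{example}\label{EX:COMPLEMENT}
Let $H=\{Q=0\}$ be any hypersurface of degree $q$ in $\Pk$, $k\geq2$. The function $\log(|Z|^q/|Q(Z)|)$ is a strictly PSH exhaustion of $V=\Pk\setminus H$. It has finitely many critical values, because its exponential is semialgebraic. A large sublevel set $W$ is thus a core of $V$. It is strictly pseudoconvex and $\OO(V)$-convex. By Theorem \ref{THM:MAIN}, $\Pk\setminus H$ is diffeomorphic to a Fatou component $\Omega$ of a hyperbolic endomorphism.

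Suppose that $Q$ is irreducible. Then $H_2(\Pk,\Omega)\cong\ZZ$ is generated by a meridian disc of $H$, and a line represents $q$ times this generator. So $H_1(\Omega)=\ZZ/q$. Since $T$ has mass one on a line and vanishes on $\Omega$, the linking number of \cite{HR} between a meridian and $T$ is $1/q$.
\end{example}

\section{Application to immediate basins}
\label{SEC:IMMEDIATE}

\begin{proof}[Proof of Theorem \ref{THM:IMMEDIATE}]
We apply Propositions \ref{PROP:ADAPTED} and \ref{PROP:TOPOLOGY}(a) with $W_0=W$ and $W_1=\emptyset$. It suffices to find affine coordinates in which (A0) holds and the coordinate subspaces are transverse to $\partial W$.

At a point of $W$ farthest from the origin, $\partial W$ is strongly convex. Choose affine coordinates $z$ centered at that point, with $W\setminus\{0\}\subset\{\re z_1<0\}$. For small $\tau>0$ the cap $W\cap\{\re z_1\geq-4\tau\}$ is convex, $\partial W$ is strongly convex along it, and $(-\tau,0,\ldots,0)\in\Int W$. Choose $\mu>0$ with $|\mu z_j|<1/2$ on $W$ for all $j$, and put
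\[
x_1=1+z_1/\tau,\qquad x_j=x_1+\mu z_j\quad(2\leq j\leq k).
\]
The cap is now $W\cap\{\re x_1\geq-3\}$. So $K$ is convex and contains the origin. At points of $W$ with $\re x_1\leq-1$ we have $\re x_j<-1/2$ for all $j$. Thus (A0) holds for small $r$ and $\kappa$.

A coordinate subspace at infinity misses $W$. Any other proper coordinate subspace contains the origin, and meets $\partial W$ only where $\re x_1>-1$. There $\partial W$ coincides with the boundary of the convex set $K$, so it is transverse to the rays from the origin.
\end{proof}

\begin{proof}[Proof of Corollary \ref{COR:BETTI}]
Let $\Omega$ be the immediate basin of an attracting fixed point, and let $j\geq1$. The map $f:\Omega\to\Omega$ is proper and has positive degree. By Poincar\'e duality, $f_*$ is therefore surjective on $H_j(\Omega;\QQ)$. On the other hand, every cycle is carried into a small ball by some iterate, so every class is killed by a power of $f_*$. A surjective endomorphism of a finite-dimensional vector space is injective. Hence $b_j$ is $0$ or $\infty$.

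Conversely, let $\mathcal S\subset\{1,\ldots,k\}$. Apply Lemma \ref{LEM:COMPLEX} and Theorem \ref{THM:IMMEDIATE} to the wedge of the spheres $S^j$, $j\in\mathcal S$. The resulting basin has $b_j=\infty$ for $j\in\mathcal S$, and $b_j=0$ for the other $j\geq1$.
\end{proof}

\begin{example}
For the basin of $[0:1:0]$ under a polynomial skew product, \cite{HR} proves that it is either a ball or has infinitely generated first homology. This alternative does not extend to general immediate basins in $\mathbb{P}^3$, even for hyperbolic polynomial maps. Taking $X=S^2$ in Lemma \ref{LEM:COMPLEX}, we obtain a simply connected basin with $b_2=\infty$. Taking for $X$ a $2$-dimensional spine of the punctured Poincar\'e homology sphere, we obtain a basin with the integral homology of a point whose fundamental group is not finitely generated.
\end{example}

\begin{example}
The function $|zw-1|^2+\frac1{10}(|z|^2+|w|^2)$ is a strictly PSH exhaustion of $\CC^2$. Take a regular sublevel set at a level close to $1/2$, and let $W$ be the component containing the circle $\{(e^{i\theta},e^{-i\theta})\}$. It is polynomially convex. The circle has infinite order in $H_1(W)$, since $z\neq0$ on $W$. Theorem \ref{THM:IMMEDIATE} gives a hyperbolic polynomial endomorphism of $\Pt$ with a bounded immediate basin $\Omega$ satisfying $b_1(\Omega)=\infty$. The affine Green's function, which is a potential for $T$ on $\CC^2$, vanishes on $\Omega$. By Stokes' Theorem every loop in $\Omega$ has linking number zero with $T$. So none of this homology is detected by linking numbers.
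\end{example}

\section{Further applications}
\label{SEC:FURTHER}

\subsection{Deciding whether a basin is simply connected}

\begin{proof}[Proof of Theorem \ref{THM:UNDECIDABLE}]
By a \emph{certificate} we mean a polynomial endomorphism $f$ with coefficients in $\QQ(i)$, a polynomial $\rho$ on $\RR^{2k}$ with rational coefficients, and rational numbers $t,r,R,\kappa$, that satisfy the assumptions of Section \ref{SUBSEC:ADAPTED} and conditions (A0)--(A3), with $W_1=\emptyset$. The sublevel sets of $\rho$ are taken within $\overline B_R$. Quantifier elimination and effective semialgebraic triangulation \cite{BPR} allow one to decide whether given data form a certificate. They also allow one to compute a presentation of $\pi_1(W)$.

Every finitely presented group $\Gamma$ is isomorphic to $\pi_1(W)$ for some certificate. Indeed, Lemma \ref{LEM:COMPLEX} and the proof of Theorem \ref{THM:IMMEDIATE} provide data with $\pi_1(W)\cong\Gamma$, where $f$ is polynomial and $\rho$ is smooth on $\CC^k$. All the conditions persist under small changes of $f$ and of the constants, and under $C^2$-small changes of $\rho$. For the convexity of $K$, this holds because $\partial W$ is strongly convex along the cap. So we may make all the data rational.

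Given a presentation of $\Gamma$, enumerate all certificates and all finite sequences of Tietze transformations, until one of the sequences turns the computed presentation of $\pi_1(W)$ into the given one. This process terminates and produces a map $f$. By Proposition \ref{PROP:TOPOLOGY}(a), the origin lies in an immediate basin of $f$ whose fundamental group is a free product of infinitely many copies of $\Gamma$. This basin is simply connected if and only if $\Gamma$ is trivial. By the Adian--Rabin Theorem \cite{Rab}, no algorithm decides triviality from a finite presentation.
\end{proof}

\subsection{Postcritically finite endomorphisms}

An endomorphism is \emph{postcritically finite} if the union $P$ of the forward images of its critical set is an algebraic hypersurface. Every iterate is then an unbranched covering over $\Pk\setminus P$. Ueda \cite[Lemma 3.8]{U98} showed that each point has a neighborhood whose iterated preimages contain just one preimage of that point in each component. The proof below strengthens this by excluding critical points of a distance function. The use of local sections over a log resolution follows Sun and Zhao \cite[Section 2]{SZ}.

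\begin{proof}[Proof of Theorem \ref{THM:PCF}]
Passing to an iterate, we may assume that $\Omega$ is a component of the basin of a fixed point. Choose affine coordinates centered at that point in which $f(\overline B_r)\subset B_r$ for all small $r$. Let $\phi(x)=|x|^2$. Let $\pi:\widetilde X\to\Pk$ be a resolution that is an isomorphism over $\Pk\setminus P$, such that $D=\pi^{-1}(P)$ has simple normal crossings. On each stratum of $(\widetilde X,D)$, including the open one, the semialgebraic function $\phi\circ\pi$ has finitely many critical values. Choose $r$ so small that none of them lies in $(0,r^2]$.

We claim that $\phi\circ f^n$ has no critical point $x$ with $0<\phi(f^n(x))<r^2$. Given such a point $x$, choose $x_i\to x$ with $f^n(x_i)\notin P$. After passing to a subsequence, $\pi^{-1}(f^n(x_i))$ converges. Take coordinates $w$ on a small polydisc about the limit, with $D=\{w_1\cdots w_l=0\}$. Let
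\[
\tau(w)=(w_1^M,\ldots,w_l^M,w_{l+1},\ldots,w_k),
\]
where $M$ is the factorial of the topological degree of $f^n$. The pull-back of the covering $f^n$ by $\pi\circ\tau$ is trivial off $D$. Hence there are finitely many holomorphic maps $\sigma$, defined off $D$, that satisfy $f^n\circ\sigma=\pi\circ\tau$ and account for all preimages. Their values stay close to the finite set $f^{-n}(f^n(x))$, so they extend holomorphically across $D$. One of them takes the value $x_i$, for infinitely many $i$, at points tending to $0$. For this one $\sigma(0)=x$. On the stratum $\{w_1=\cdots=w_l=0\}$ we have $\phi\circ f^n\circ\sigma=\phi\circ\pi$, and the right side is not critical at $0$. This proves the claim.

Let $G$ be a component of $f^{-n}(B_r)$. The function $\phi\circ f^n:G\to[0,r^2)$ is proper. Its only critical points are its finitely many zeros, which are strict minima. Rescale its negative gradient to a complete vector field on $G$. The basins of the minima are open and partition $G$, so there is only one minimum. The flow then carries any compact subset of $G$ into a coordinate ball. Thus every compact subset of $G$ lies in an open subset of $G$ diffeomorphic to $\RR^{2k}$.

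Every compact subset of $\Omega$ lies in some such $G\subset\Omega$, so $\Omega$ has the same property. By the theorem of Brown and Stallings (see \cite{Mil}), a manifold with this property is diffeomorphic to $\RR^{2k}$.
\end{proof}

\subsection{Remaining questions}

Our construction prescribes the topology of one Fatou component. It does not prescribe the rest of the Fatou set, and we have not classified the components of infinite topological type. Among immediate basins, the case of finite type is also unsettled. By the proof of Corollary \ref{COR:BETTI}, an immediate basin that has a core is rationally acyclic.

\begin{question}
Is every immediate attracting basin that has a core diffeomorphic to a ball?
\end{question}

For $k=2$, Theorems \ref{THM:MAIN} and \ref{THM:IMMEDIATE} hold, but (T1) does not. Rational convexity then imposes additional restrictions of symplectic origin \cite{NS}. Theorem \ref{THM:IMMEDIATE}, applied to a ball and to large cores of $\CC^*\times\CC$ and $(\CC^*)^2$, realizes three of the four vectors in $\{0,\infty\}^2$.

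\begin{question}
Can an immediate attracting basin in $\Pt$ have $b_1=0$ and $b_2=\infty$?
\end{question}

\end{document}
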